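\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Ric}{\operatorname{Ric}}

\title[An inverse problem for the Einstein--Boltzmann system]{Determination of the spacetime and the gas in the Einstein--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an inverse problem for the Einstein--Boltzmann system on a globally hyperbolic spacetime. An observer rearranges the momenta of the gas particles near a world line and records the response there. We show that these measurements determine the collision kernel and, up to isometry, the metric in the whole causal diamond of the observer. If the cross section has a power law expansion at high energy, as for hard spheres, they also determine the distribution function in the diamond. All particles are massive. The sources conserve particle number and energy-momentum and keep the distribution nonnegative. No smallness, symmetry or linearization stability is assumed, and conjugate points are allowed. The proof applies the higher-order linearization scheme, up to order four, to beams that collide but do not gravitate.
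\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation.}
Relativistic kinetic theory models a dilute gas whose particles fall freely between binary collisions and whose energy and momentum curve the spacetime. The governing equations form the Einstein--Boltzmann system, a basic matter model in cosmology and astrophysics \cite{CK,Ringstrom}.

Let $(M,g)$ be a time oriented four dimensional Lorentzian manifold of signature $(-,+,+,+)$. We write $p\cdot q=g(p,q)$ and $|p|^2=p\cdot p$. Let $\PP$ be the bundle of future unit timelike vectors. Each fiber $\PP_x$ is a hyperbolic $3$-space, with volume element $dp$. Let $X_g$ be the geodesic vector field on $\PP$. The system for $g$ and the distribution function $f$ is
\begin{align}\label{EB}
\Ric(g)-\tfrac12R_g\,g+\Lambda g=\int_{\PP_x}f\,p^\flat\otimes p^\flat\,dp,\qquad X_gf=Q(f,f).
\end{align}
With $\delta_0$ denoting the Dirac measure, the collision operator is
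\begin{align*}
Q(F,G)(p)=\int W\,\delta_0(p+q-p'-q')\,[F(p')G(q')-F(p)G(q)]\,dq\,dp'dq'.
\end{align*}
The kernel $W$ depends on $\mathsf t=-|p-p'|^2\le0$ and $\mathsf u=-|p-q'|^2\le 0$. We put $\mathsf s=-|p+q|^2=4-\mathsf t-\mathsf u$. We assume throughout that $W$ is smooth on $(-\infty,0]^2$, has polynomially bounded derivatives, and satisfies
\begin{align}\label{W}
0<W(\mathsf t,\mathsf u)=W(\mathsf u,\mathsf t)\le C\mathsf s.
\end{align}
For example, hard spheres correspond to $W=c\,\mathsf s$ with a constant $c>0$.

A \emph{background} is a smooth solution of \eqref{EB} such that $(M,g)$ is globally hyperbolic, $f\ge0$, and $f$ \emph{decays exponentially}. The last condition means that over each compact set there is $\beta>0$ for which every derivative of $f$ is $O(e^{-\beta p^0})$, where $p^0$ is the energy in a smooth frame. The Einstein static universe filled with an equilibrium gas is an explicit example. For the forward problem we refer to \cite{BCB,Bichteler,LR}.

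\subsection{Inverse Problem.}
We ask whether an observer can find the surrounding spacetime, and the gas in it, by local experiments. Let $x^-$ and $x^+$ be two events on a world line. The \emph{laboratory} is an open set $V$ which is a union of future timelike curves from $x^-$ to $x^+$, with the endpoints removed. Every neighborhood of the world line contains such a set. We assume that there is gas in the laboratory, that is, $f(x,\cdot)\not\equiv0$ for $x\in V$. The region to be determined is the causal diamond
$$
D=I^+(x^-)\cap I^-(x^+).
$$

A source $S\in C_c^\infty(\PP|_V)$ is \emph{conservative} if
\begin{align}\label{cons}
\int_{\PP_x}S\,dp=0,\qquad\int_{\PP_x}S\,p\,dp=0\qquad\hbox{for all }x\in V.
\end{align}
It is \emph{admissible} if, in addition, it is real and the closure of $\{S<0\}$ lies in $\{f>0\}$. Such a source only rearranges the momenta of particles that are present.

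We identify the mass shell of a metric $\tilde g$ near $g$ with $\PP$ through the linear isometry $b=(g^{-1}\tilde g)^{-1/2}$ from $(T_xM,g)$ to $(T_xM,\tilde g)$, as in \cite{BG}. This leaves $Q$ and \eqref{cons} unchanged. Let $S_1,\dots,S_n$ be admissible, and let $K\subset V$ be the projection of their supports. A \emph{response} is a smooth family $(g_\eps,f_\eps)$, $\eps\in[0,\eps_0]^n$, defined near $J^-(x^+)$, with the following properties. It solves the Einstein equation in \eqref{EB} and
\begin{align}\label{forced}
X_{g_\eps}f_\eps=Q(f_\eps,f_\eps)+\eps_1S_1+\dots+\eps_nS_n.
\end{align}
It equals $(g,f)$ at $\eps=0$ and outside $J^+(K)$. Finally, $f_\eps$ is nonnegative and decays exponentially together with its $\eps$-derivatives. Responses exist by Theorem~\ref{thm:wp}. The measurement map is
$$
\A(S_1,\dots,S_n)=\{\hbox{germ at $\eps=0$ of }(g_\eps,f_\eps)|_V:\ (g_\eps,f_\eps)\hbox{ is a response}\}.
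$$
It is set valued because we impose no gauge. The observer cannot know a gauge that is defined through the unknown exterior.

For the classical Boltzmann equation, Lai, Uhlmann and Yang \cite{LUY} obtained information on the collision kernel by evaluating the second linearization on two concentrated beams, so that a single collision is isolated. The present paper is built on this idea. Later work treats equilibrium states \cite{LO}, time dependent kernels \cite{LY} and the BGK model \cite{LZ}. The use of higher-order linearization to create point interactions is due to Kurylev, Lassas and Uhlmann \cite{KLU}.

Inverse problems for the Einstein equations have been studied for matter fields that obey wave equations. Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} determined the conformal class in $D$ for the Einstein--scalar field system, assuming that four of the fields have independent gradients. Uhlmann and Wang \cite{UW} determined the metric under a microlocal linearization stability condition. Vacuum backgrounds of the Einstein--Maxwell system are treated in \cite{LUW}.

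The closest result is that of Balehowsky, Kujanp\"a\"a, Lassas and Liimatainen \cite{BKLL}. They determine $(D,g)$ from the relativistic Boltzmann equation on a fixed spacetime. In their work the gas does not gravitate, there is no background gas, and collisions must produce photons, which are then observed. They point out that removing the last condition would require a different construction of the manifold.

We know of no published result for the coupled system \eqref{EB}. It presents three difficulties. The sources are constrained by conservation and positivity. A beam gravitates and scatters off the unknown gas, so already the first linearization is a coupled wave--transport system. Finally, collisions of massive particles do not provide the light observation sets on which \cite{BKLL,KLOU,KLU,UW} rely.

\subsection{Main Results.}
We say that two backgrounds $(M_m,g_m,f_m)$, $m=1,2$, \emph{share the laboratory} $V$ if they have a neighborhood of $\overline V$ in common, on which the metrics, time orientations and distributions agree. Their diamonds are denoted by $D_m$.

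\begin{theorem}[Spacetime and kernel]\label{thm1}
Let $(M_m,g_m,f_m)$ be backgrounds with kernels $W_m$ that share the laboratory $V$. If $\A_1=\A_2$, then $W_1=W_2$, and there is a time orientation preserving isometry $\Psi:(D_1,g_1)\to(D_2,g_2)$ which is the identity on $V$.
\end{theorem}

Let $\langle W\rangle(\mathsf s)$ be the average of $W$ over the scattering directions, and let $\rho$ be the hyperbolic distance between $p$ and $q$. The \emph{collision frequency} is $\nu(x,p)=\int B(p,q)f(x,q)\,dq$, where
\begin{align}\label{B}
B(p,q)=\int W\,\delta_0(p+q-p'-q')\,dp'dq'=2\pi\tanh(\rho/2)\,\langle W\rangle,\qquad\mathsf s=4\cosh^2(\rho/2).
\end{align}

\begin{theorem}[Distribution function]\label{thm2}
In the setting of Theorem~\ref{thm1}, we have $\nu_1=\nu_2\circ d\Psi$ on all of $\PP|_{D_1}$. Suppose also that
\begin{align}\label{symbol}
\langle W\rangle(\mathsf s)\sim\sum_kc_k\,\mathsf s^{a_k}\quad\hbox{as }\mathsf s\to\infty,\qquad a_k\downarrow-\infty,
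\end{align}
and that the expansion can be differentiated termwise. Then $f_1=f_2\circ d\Psi$ on all of $\PP|_{D_1}$.
\end{theorem}

\begin{corollary}[Hard spheres]\label{cor}
If $W=c\,\mathsf s$, then $\A$ determines $(D,g,f)$ up to isometry. With $\Delta$ the Laplacian of $\PP_x$,
$$
f=-\frac1{32\pi^2c}\,(\Delta+1)(\Delta-3)\,\nu .
$$
\end{corollary}

\begin{remark}
The region $D$ is the natural limit, since the responses constructed below, restricted to $V$, depend only on the background in $D$. Theorem~\ref{thm2} includes particles whose geodesics never meet the laboratory. Without \eqref{symbol} we obtain only $\nu$, and we make no claim about $f$.
\end{remark}

Our beams oscillate rapidly in the momentum variable. Their moments are then negligible, by the mechanism behind velocity averaging \cite{GLPS}. So they produce no gravitational field, and the gas only attenuates them. Yet two such beams can collide and create a third one. The second linearization tells which triples of geodesics form a collision, and which Jacobi fields vanish at the collision point. At high energy these fields label the point, and this gives Theorem~\ref{thm1}. This step is related in spirit to the broken geodesic rigidity of \cite{KLU10}. For Theorem~\ref{thm2}, the fourth linearization produces a cascade of three collisions, one leg of which has an arbitrary prescribed momentum.

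\subsection{Outline.} Section~\ref{sec2} contains estimates for $Q$ and the well-posedness of the forced system. In Section~\ref{sec3} we linearize, construct the beams and prove Theorem~\ref{thm1}. Section~\ref{sec4} constructs the cascade and proves Theorem~\ref{thm2} and Corollary~\ref{cor}.

\section{Preliminaries}\label{sec2}
We fix a smooth time function $t$ whose level sets are spacelike Cauchy surfaces \cite{BS}, and measure $p^0$ with respect to their unit normal. Standard facts about causality and cut points are taken from \cite{BEE}.

Let $\Z$ denote either the horizontal lift of a vector field on $M$, or the vertical field generated by a section of $\mathfrak{so}(TM,g)$. Such fields are familiar from the vector field method \cite{FJS}. Since $W$ is Lorentz invariant,
\begin{align}\label{leibniz}
\Z Q(F,G)=Q(\Z F,G)+Q(F,\Z G).
\end{align}
We write $Q=Q_+-Q_-$ for the gain and loss terms, and $\|F\|_\beta^2=\int|F|^2e^{\beta p^0}p^0\,dp$.

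\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item Locally uniformly in $\beta>0$, we have $\|Q_\pm(F,G)/p^0\|_\beta\le C\|F\|_\beta\|G\|_\beta$.
\item We have $Q(f,\phi)+Q(\phi,f)=-\nu\phi+\K\phi$, where $\K\phi(p)=\int k(x,p,p')\phi(p')\,dp'$. If $(\rho,\vartheta)$ are the polar coordinates of $p'$ about $p$, then $\rho k$ is smooth in $(x,p,\rho,\vartheta)$ up to $\rho=0$. Off the diagonal, $k$ and its derivatives decay exponentially in $p^0$ for bounded $p'$, and grow at most polynomially in $p'^0$ for bounded $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{W} and \eqref{B}, $B(p,q)\le Cp^0q^0$. This gives the bound for $Q_-$. The Cauchy--Schwarz inequality and $p^0+q^0=p'^0+q'^0$ give
$$
|Q_+(p)|^2\le Cp^0e^{-\beta p^0}\int W\delta_0(p+q-p'-q')\,e^{\beta(p'^0+q'^0)}|F(p')G(q')|^2\,dq\,dp'dq'.
$$
Multiply by $e^{\beta p^0}/p^0$ and integrate in $p$. The integral in $(p,q)$ produces $B(p',q')\le Cp'^0q'^0$, and the bound follows.

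(2) Let $v=p-p'$ and $\hat v=v/|v|$. Integrating out $q$ yields the Carleman representation
$$
k=\frac2{|v|}\int Wf(x,q')\,\delta_0\big(\hat v\cdot q'-|v|/2\big)\,dq'-f(x,p)B(p,p').
$$
Both $|v|=2\sinh(\rho/2)$ and $\hat v=-p\sinh(\rho/2)-\vartheta\cosh(\rho/2)$ are smooth up to $\rho=0$. The surface of integration is regular, and $q'^0\ge p^0-p'^0$ on it. The claims follow from this, \eqref{B} and the decay of $f$.
\end{proof}

\subsection{Well-posedness}
Write $\tilde g=g+h$ and $\tilde f=f+\phi$, and let $\nabla$ be the connection of $g$. The wave gauge condition is $\Upsilon=0$, where $\Upsilon_\mu=\tilde g^{\alpha\beta}(\nabla_\alpha h_{\beta\mu}-\frac12\nabla_\mu h_{\alpha\beta})$.

\begin{theorem}[Well-posedness]\label{thm:wp}
Any admissible sources $S_1,\dots,S_n$ have a response in wave gauge.
\end{theorem}
\begin{proof}
Let $S=\sum\eps_jS_j$ and $\tilde X=X_{\tilde g}$, and write $X=X_g$. Replacing $\Ric(\tilde g)$ by $\Ric(\tilde g)-\tilde\nabla_{(\mu}\Upsilon_{\nu)}$ gives the reduced system
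\begin{equation}\label{reduced}
\begin{aligned}
\tilde g^{\alpha\beta}\nabla_\alpha\nabla_\beta h&=N(x,h,\nabla h)+N'(x,h)\int\phi\,p\otimes p\,dp,\\
\tilde X\phi&=-\nu\phi+\K\phi+Q(\phi,\phi)-(\tilde X-X)f+S,
\end{aligned}
\end{equation}
with smooth $N,N'$ and $N(x,0,0)=0$. Here $\tilde X$ is the horizontal lift of $bp$ plus a vertical field whose generator is linear in $p$ and in $\nabla h$.

Fix $T>t(x^+)$. The set $J^+(K)\cap\{t\le T\}$ is compact. Near it choose finitely many fields $\Z_i$ which generate all fields $\Z$ tangent to the level sets of $t$. For $h$ small in $C^1$ we have $\tilde Xt\simeq p^0$ and
$$
(\tilde Xt)^{-1}\tilde X=\p_t+\sum a_i\Z_i .
$$
The $a_i$ are quotients of linear forms in $p$, so they stay bounded under repeated vertical differentiation. Moreover $|\tilde Xp^0|\le C(p^0)^2$. Hence the weight $e^{\beta(t)p^0}$, with $\beta(t)=\beta_0e^{-C_1t}$ and $C_1$ large, decreases along the trajectories. Take $\beta_0$ small compared with the decay rate of $f$, and put
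$$
E_k(t)=\|h\|_{H^{k+1}}+\|\p_th\|_{H^k}+\sum_{|\alpha|\le k}\big\|\,\|\Z^\alpha\phi\|_{\beta(t)}\big\|_{L^2},
$$
where the norms are taken on the level set. Apply $\Z^\alpha$ to the second equation of \eqref{reduced}. The commutators are combinations of the $\Z^{\alpha'}$ with $|\alpha'|\le|\alpha|$, and their coefficients contain at most $|\alpha|+1$ derivatives of $h$. The collision terms are controlled by \eqref{leibniz} and Lemma~\ref{lem:Q}(1), and the moment of $\phi$ by $E_k$. Together with the energy estimate for the wave equation and Moser's inequalities, this gives
\begin{align}\label{energy}
E_k(t)\le C_k|\eps|+C_k\int_{-\infty}^tE_k(t')\,dt'
\end{align}
for every $k$, as long as $E_{k_0}$ is small for one fixed large $k_0$.

Now iterate from zero, solving at each step a linear wave equation and a linear transport equation whose coefficients and right sides come from the previous step. The iterates vanish outside $J^+(K)$, because there the coefficients are those of the background and the right sides vanish. By the estimates leading to \eqref{energy}, for small $\eps_0$ they are $O(\eps_0)$ in $E_{k_0}$ and bounded in every $E_k$ on $\{t\le T\}$. Their differences converge in $E_0$. The equations contain no $\eps$-derivatives, so we may treat $\eps/\eps_0$ as additional space variables in the norms. The limit is therefore smooth in $(\eps,x,p)$ and decays exponentially.

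Collisions conserve energy-momentum, so by \eqref{cons} the stress-energy tensor is divergence free. The Bianchi identity gives $\Box_{\tilde g}\Upsilon+\Ric(\tilde g)\Upsilon=0$. Hence $\Upsilon=0$, and the Einstein equation holds.

For small $\eps$ we have $\tilde f>0$ on the closures of the sets $\{S_j<0\}$. Thus $S\ge0$ wherever $\tilde f<0$, and the negative part $\tilde f^-$ satisfies
$$
\tilde X\tilde f^-\le Q_-(\tilde f^-,|\tilde f|)+Q_+(|\tilde f|,\tilde f^-)+Q_+(\tilde f^-,|\tilde f|).
$$
The weighted $L^2$ estimate and Gronwall's inequality give $\tilde f^-=0$.
\end{proof}

The linearization of \eqref{reduced} at zero has the form
$$
L(h,\phi)=\big(Ph-\mathcal M\phi,\ (X+\nu-\K)\phi+Y_hf\big).
$$
Here $P$ is a wave operator and $\mathcal M\phi$ is linear in the second moments of $\phi$. The term $Y_hf$ is linear in $(h,\nabla h)$, with coefficients that are smooth and decay exponentially.

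Below, everything depends on a parameter $\delta\to0$. A family is \emph{temperate} on an open set $\Omega\subset M$ if, over compact subsets, each derivative is $O(\delta^{-N})$ for some $N$. It is \emph{negligible} if each derivative is $O(\delta^N)$ for all $N$. For functions on $\PP$ these bounds include a factor $e^{-\beta p^0}$ with a locally fixed $\beta>0$. We write $\equiv$ for equality modulo negligible terms.

\begin{remark}\label{rem:L}
The same iteration gives a unique retarded inverse $L^{-1}$, with $L^{-1}F$ supported over the causal future of the support of $F$. By the energy estimates and Sobolev embedding, each seminorm of $L^{-1}F$ is bounded by finitely many seminorms of $F$. Let $\Omega=I^-(y)$, and let $F$ be supported over $J^+(K)$. Inserting a cutoff, we see that if $F$ is temperate or negligible on $\Omega$, then so is $L^{-1}F$.
\end{remark}

\section{Determination of the spacetime}\label{sec3}
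From now on $\A_1=\A_2$. We first reduce the measurements to multilinear quantities, and then evaluate these on beams.

\subsection{Linearization}
Since there is gas over each point of $V$, and $1,p^0,\dots,p^3$ are linearly independent on open subsets of $\PP_x$, we can choose dual functions locally and patch them by a partition of unity. We obtain an operator $G\mapsto G^\sharp$, depending linearly on these five moments of $G$, such that $G-G^\sharp$ is conservative and $G^\sharp$ has compact support in $\{f>0\}$.

Let $S$ be real and conservative, and take $G\in C_c^\infty$ with $G\ge|S|$. Then $G-G^\sharp$ and $S+G-G^\sharp$ are admissible. So every complex conservative source is a linear combination of admissible ones. Substituting complex linear forms for the parameters in the Taylor series of a response, we may therefore use complex conservative sources $S_1,\dots,S_n$. We take them temperate and supported in a fixed compact set.

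For nonempty $A\subset\{1,\dots,n\}$, let $u_A=(h_A,\phi_A)$ be the coefficient of $\eps_A=\prod_{j\in A}\eps_j$ in the wave gauge response. By \eqref{reduced}, $Lu_j=(0,S_j)$, and for $|A|\ge2$,
\begin{align}\label{hier}
Lu_A=\Big(0,\sum_{\emptyset\ne A'\subsetneq A}Q(\phi_{A'},\phi_{A\setminus A'})\Big)+R_A .
\end{align}
Every term of $R_A$ contains some $h_{A'}$ with $A'\subsetneq A$, or a derivative of it, as a factor. All $u_A$ are temperate.

\subsection{Linearization of the measurement map}
The next lemma removes the unknown gauge. Superscripts indicate the spacetime.

\begin{lemma}\label{lem:gauge}
Let $y\in V\cup\{x^+\}$ and $\Omega_m=I^-_m(y)$, and assume that $V\cap\Omega_1=V\cap\Omega_2=:V'$. Suppose that $h^{(m)}_{A'}$ is negligible on $\Omega_m$ for all $A'\subsetneq A$ and $m=1,2$. Then over $V'$, the difference $\phi_A^{(2)}-\phi_A^{(1)}$ is, modulo negligible terms, a combination of first derivatives of $f$ with temperate coefficients depending only on $x$.
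\end{lemma}
\begin{proof}
By hypothesis, some response $U'$ in $M_2$ agrees over $V$ with the wave gauge response in $M_1$. We work with Taylor series modulo $\eps_1^2,\dots,\eps_n^2$. Pull $U'$ back by the formal flow of $\xi=\sum\eps_{A'}\xi_{A'}$. The wave gauge condition for the result is a triangular system of equations
$$
\Box\xi_{A'}+\Ric(\xi_{A'})=\hbox{terms in $U'$ and in the $\xi_{A''}$ with }A''\subsetneq A'.
$$
Its retarded solution is supported in $J_2^+(K)$. The coefficients $\hat u_{A'}$ of the pullback solve the reduced equations with the pulled back source.

Let $A'\subset A$, and assume inductively that $\xi_{A''}$ is negligible on $V'$ for all $A''\subsetneq A'$. The source is supported over $V$, and up to order $A'$ the pullback changes it only by terms containing these fields. Remark~\ref{rem:L} gives $\hat u_{A'}\equiv u^{(2)}_{A'}$ on $\Omega_2$. Over $V'$ the definition of the pullback then gives
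\begin{align}\label{lie}
u^{(2)}_{A'}\equiv u^{(1)}_{A'}+\mathrm{Lie}_{\xi_{A'}}(g,f).
\end{align}
The second component of the last term is a combination of first derivatives of $f$, with coefficients linear in $\xi_{A'}$ and $\nabla\xi_{A'}$.

For any vector field $\xi$, the tensor $\nabla^2\xi$ is a linear combination of $\nabla(\mathrm{Lie}_\xi g)$ and curvature terms linear in $\xi$. Each point of $V'$ is joined, by a past timelike curve in $V'$, to points near $x^-$, where $\xi_{A'}=0$. Integrating along such curves, we see that $\xi_{A'}$ is temperate or negligible on $V'$ whenever $\mathrm{Lie}_{\xi_{A'}}g$ is. By \eqref{lie} it is negligible if $A'\ne A$, which closes the induction, and it is temperate if $A'=A$.
\end{proof}

\subsection{Beams}
A \emph{ray} is an integral curve of $X$, parametrized by proper time $s$. We also use this word for its projection to $M$. Near a compact segment of a ray, choose coordinates $(t,\omega)$ on $\PP$, where $\omega\in\R^6$ consists of first integrals of $X$ vanishing on the ray.

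Let $\Phi=\zeta\cdot\omega$ with $\zeta\in\R^6$. The differential $d\Phi$ is constant on solutions of the linearized flow. So there is a unique Jacobi field $J\perp p$ along the ray with
$$
d\Phi(Y,\dot Y)=J\cdot\dot Y-\dot J\cdot Y ,
$$
where $Y$ and $\dot Y$ are the horizontal and vertical components. Thus $J$ is the gradient of $\Phi$ in $p$, and $-\dot J$ is its horizontal gradient. All Jacobi fields below are orthogonal to the ray. On a ray that starts in $V$, we identify the Jacobi fields in $M_1$ and $M_2$ through their initial data.

The class $\B^m$ of \emph{beams} consists of the families
$$
\phi=\delta^me^{i\Phi/\delta^2}a_\delta(t,\omega/\delta),
$$
supported in a fixed thin tube around the ray, for which each $(\delta\p_t)^ka_\delta(t,\cdot)$ is bounded in the Schwartz class, uniformly in $t$ and $\delta$. A beam is negligible away from its ray. We call $a_\delta$ its \emph{profile}. The retarded inverse $\mathcal G$ of $X+\nu$ integrates along rays with the weight $\exp(-\int\nu\,ds)$, so it preserves $\B^m$.

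\begin{lemma}\label{lem:beam}
Assume that $J$ has no zero on the segment.
\begin{enumerate}
\item Let $\phi\in\B^m$, and let all $p$-derivatives of $F(x,p)$ be bounded by one fixed power of $\delta^{-1}$. Then $\int F\phi\,dp=O(\delta^\infty)$. The moments of $\phi$ are negligible.
\item The operator $\K$ maps $\B^m$ into $\B^{m+2}$, modulo negligible terms.
\item Let $\Omega=I^-(y)$. Suppose that the segment starts before the support of $S\in\B^m$ and ends outside $\overline\Omega$. If $\mathcal GS\in\B^{m'}$, then $L^{-1}(0,S)\equiv(0,\phi)$ on $\Omega$, where $\phi-\mathcal GS\in\B^{m'+2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $p$-gradient of $\Phi$ does not vanish in a thin tube. Each integration by parts in $p$ gains $\delta^2$ from the phase and loses at most $\delta^{-1}$ on the profile.

(2) Split $k$ smoothly at $|p-p'|\sim\delta$. By Lemma~\ref{lem:Q}(2), each derivative of the outer part costs at most $\delta^{-1}$, so the argument in (1) shows that it contributes a negligible term. The inner part is an integral of the translates $\phi(x,p+v)$, $|v|\lesssim\delta$, against a kernel of size $|v|^{-1}$ that is smooth in $(x,p)$. These translates are uniformly in $\B^m$, because applying $\delta\p_t$ or $\delta\p_\omega$ to $\delta^{-2}(\Phi(x,p+v)-\Phi(x,p))$ gives bounded functions. The kernel has $L^1$ norm $O(\delta^2)$.

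(3) Let $\phi$ be an asymptotic sum of the beams $(\mathcal G\K)^k\mathcal GS\in\B^{m'+2k}$, cut off outside $\overline\Omega$. Then $(X+\nu-\K)\phi\equiv S$ on $\Omega$, and $\mathcal M\phi\equiv0$ by (1). Thus $L(0,\phi)\equiv(0,S)$, and Remark~\ref{rem:L} applies.
\end{proof}

To launch a beam from $z\in\PP|_V$, choose $\omega$ near $z$. Let $\theta(x)\ge0$ be a cutoff which is not zero on the ray and is supported near a short piece of it just after $z$. Put
\begin{align}\label{source}
G=\theta\,e^{i\Phi/\delta^2}e^{-|\omega|^2/\delta^2},
\end{align}
cut off to the tube, and use the conservative source $G-G^\sharp$. This source is the same in both spacetimes. If $J$ has no zero, then $G^\sharp\equiv0$. By Lemma~\ref{lem:beam}, the first linearization is a beam in $\B^0$ with negligible $h$. Beyond the support of $\theta$ its profile converges to $\alpha(s)e^{-|\xi|^2}$, where $\xi=\omega/\delta$ and
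\begin{align}\label{alpha}
\alpha(s)=\int\theta(s')\exp\Big(-\int_{s'}^s\nu\Big)\,ds'>0 .
\end{align}
A \emph{detector} $\Theta$ is the complex conjugate of a function of the form \eqref{source}, with $\theta$ supported just before $z$. If its Jacobi field has no zero, Lemmas~\ref{lem:gauge} and \ref{lem:beam}(1) give
\begin{align}\label{detect}
\int\Theta\,\phi_A^{(1)}=\int\Theta\,\phi_A^{(2)}+O(\delta^\infty),
\end{align}
whenever the hypotheses of Lemma~\ref{lem:gauge} hold and $\Theta$ is supported over $V'$.

We need two facts about Jacobi fields. For a point $x$ on a ray, let $\LL_x$ be the three dimensional space of Jacobi fields vanishing at $x$. A space of Jacobi fields is \emph{isotropic} if the Wronskian vanishes on it. Each $\LL_x$ is isotropic.

\begin{lemma}\label{lem:generic}
Let $\mathcal J$ be an affine space of Jacobi fields on a compact segment of a ray. Suppose that its direction space contains an isotropic plane, and that its elements have no common zero. Then almost every $J\in\mathcal J$ has no zero.
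\end{lemma}
\begin{proof}
Extend the plane to a three dimensional isotropic space. Since $g$ is positive on $p^\perp$, the focal points of this space are isolated. So evaluation at $s$ is injective on the plane for all but finitely many $s$. Away from these values, $\{(s,J):J(s)=0\}$ lies in countably many submanifolds of codimension two in $\R\times\mathcal J$. Its projection to $\mathcal J$ has measure zero. At each exceptional $s$, the fields with $J(s)=0$ lie in a proper affine subspace.
\end{proof}

\begin{lemma}\label{lem:label}
There is $E_*$ such that the following holds in both spacetimes. If a ray has energy at least $E_*$ at some point of $\overline V$, then $x\mapsto\LL_x$ is injective on its part in $J^+(x^-)\cap J^-(x^+)$.
\end{lemma}
\begin{proof}
If $\LL_x=\LL_{\tilde x}$ and $\tilde x=\exp_xv\ne x$, then $d\exp_x$ has rank one at $v$. Suppose this happens along rays whose energies tend to infinity. By global hyperbolicity, a subsequence of the vectors $v$ converges. The limit $v$ is null or zero, and $d\exp$ has rank at most one there. At $v=0$ the rank is four. If $v$ is null, take $w$ with $v\cdot w\neq0$. By the Gauss lemma, the image of $v$ is a nonzero null vector which is not orthogonal to the image of $w$. So the rank is at least two, a contradiction.
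\end{proof}

\subsection{Collision of two beams}
A \emph{collision} $(p_1,p_2)\to p_3$ at $x$ consists of distinct $p_1,p_2,p_3\in\PP_x$ such that $r:=p_1+p_2-p_3\in\PP_x$. Equivalently,
\begin{align}\label{sphere}
-p_1\cdot p_3-p_2\cdot p_3=1-p_1\cdot p_2,
\end{align}
which says that $p_3$ lies on the sphere in $\PP_x$ with diameter $p_1p_2$. The $p_j$ are then linearly independent, and $\Pi_jr\ne0$, where $\Pi_j$ is the projection onto $p_j^\perp$. Using $dq=2\delta_0(|q|^2+1)d^4q$, we can write
\begin{align}\label{gain}
Q_+(\phi_1,\phi_2)(x,p_3)=2\int W\,\delta_0(|r|^2+1)\,\phi_1(x,p_1)\phi_2(x,p_2)\,dp_1dp_2 .
\end{align}

Consider three rays forming a collision at $x$. By Lagrange multipliers, the phase $\Phi_1+\Phi_2-\Phi_3$, restricted to the twelve dimensional manifold of all collisions $(x,p_1,p_2,p_3)$, is stationary there exactly when
\begin{align}\label{compat}
J_j(x)=\mu\,\Pi_jr\ \ (j=1,2,3)\ \hbox{ for some }\mu\in\R,\qquad\dot J_1(x)+\dot J_2(x)=\dot J_3(x).
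\end{align}
The solutions $(J_1,J_2,J_3)$ form a six dimensional space $\N_x$. Its projection to each ray is a four dimensional space containing $\LL_x$. Lemma~\ref{lem:generic} applies to these projections, in either spacetime.

The space $\N_x$ determines $\LL_x$ on the first ray. Indeed, if $J_2=0$ or $J_3=0$, then $\mu=0$, and $\dot J_1(x)$ is an arbitrary vector orthogonal to $p_1,p_3$ or to $p_1,p_2$, respectively. These two planes span $p_1^\perp$. In the same way $\N_x$ determines $\LL_x$ on the second ray.

Let $z_1,z_2,z_3\in\PP|_V$. We follow the rays of $z_1,z_2$ forward and the ray of $z_3$ backward, until they have left $J^+(x^-)\cap J^-(x^+)$. We call the triple \emph{regular} if it lies on three distinct geodesics in each spacetime. Two of the rays then have only finitely many common points. We place the cutoffs $\theta$ before the first of them.

\begin{proposition}\label{prop:two}
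Let $(z_1,z_2,z_3)$ be regular, and let $J_1,J_2,J_3$ have no zeros in either spacetime. Then the sum
\begin{align}\label{sum}
\sum_xc_x\,W\,\alpha_1\alpha_2\alpha_3
\end{align}
has the same value in $M_1$ and $M_2$. It runs over the points $x$ where the rays form a collision with $(J_1,J_2,J_3)\in\N_x$. The $\alpha_j$ are the attenuations \eqref{alpha} up to $x$, with time reversed for $j=3$. The number $c_x$ is nonzero and does not depend on $f$ or $W$.
\end{proposition}
\begin{proof}
Launch beams from $z_1,z_2$, put a detector $\Theta$ at $z_3$, and take $\Omega=I^-(x^+)$. Since $h_1$ and $h_2$ are negligible, \eqref{detect} holds for $A=\{1,2\}$, and \eqref{hier} gives
$$
(X+\nu-\K)\phi_{12}+Y_{h_{12}}f\equiv Q(\phi_1,\phi_2)+Q(\phi_2,\phi_1).
$$
The proof of Lemma~\ref{lem:beam}, run backward in time for the transposed operator, gives a beam $\psi$ on the third ray with $(-X+\nu-\K^t)\psi=\Theta+O(\delta^\infty)$ over $J^+(K)$. The error grows at most polynomially in $p^0$, so it can be integrated against $\phi_{12}$.

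Multiply the equation by $\psi$ and integrate. The term with $Y_{h_{12}}f$ is $O(\delta^\infty)$ by Lemma~\ref{lem:beam}(1). So are the loss terms, since $\psi$ and $\phi_j$ concentrate on disjoint curves of $\PP$. Hence
$$
\int\Theta\,\phi_{12}=2\int\psi\,Q_+(\phi_1,\phi_2)+O(\delta^\infty).
$$
By \eqref{gain}, this is an integral over the manifold of collisions. Its integrand is negligible except near the finitely many collisions of the three rays. At each of them the map to $(\omega_1,\omega_2,\omega_3)$ is an immersion, because $p_1$ and $p_2$ are not parallel. After rescaling by $\delta$, the amplitude is thus bounded in the Schwartz class of $\R^{12}$.

If \eqref{compat} fails, integration by parts shows that the contribution is $O(\delta^\infty)$. If it holds, the phase vanishes to second order, and the contribution is $\delta^{12}(c_xW\alpha_1\alpha_2\alpha_3+o(1))$. Here $c_x$ is a positive multiple of the integral of $e^{\mathcal Q}$, where $\mathcal Q$ is a complex quadratic form with negative definite real part. So $c_x\ne0$, and \eqref{detect} gives the claim.
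\end{proof}

\begin{corollary}\label{cor:transfer}
Let $(z_1,z_2,z_3)$ be regular, and let $z_1$ have energy at least $E_*$. If the rays form a collision at $x\in M_1$, then they form a collision at a point $x'\in D_2$, and $\LL_{x'}=\LL_x$ on the first two rays.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:label}, any other collision point $\tilde x$ in $M_1$ has $\N_{\tilde x}\ne\N_x$. By Lemma~\ref{lem:generic}, almost every element of $\N_x$ has no zeros in either spacetime and lies in no other $\N_{\tilde x}$. For such an element, the sum \eqref{sum} in $M_1$ has exactly one term, so the sum in $M_2$ is not empty. Thus almost all of $\N_x$ is covered by the finitely many spaces $\N_{x'}$. Therefore $\N_x=\N_{x'}$ for one of them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
We compactify $\PP_x$ by adding the future null directions. Let $x_0\in D$. Every timelike curve from $x^-$ to $x^+$ crosses $\p J^-(x_0)$ and $\p J^+(x_0)$. So some null geodesic through $x_0$ meets $V$ before $x_0$, and some null geodesic meets $V$ after $x_0$. Both conditions on the null direction $\ell$ are open.

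At such a meeting point fix a spacelike hypersurface in $V$, so small that causal curves of either spacetime cross it at most once. For $(x,p)$ near $(x_0,\ell)$, let $z(x,p)$ be the point where the ray of $(x,p)$ crosses it. We call a small neighborhood $\U$ of $(x_0,\ell)$, with connected fibers, an incoming or outgoing \emph{window}. We take windows so small that $z(x,p)$ has energy at least $E_*$.

Let $\ell_1\ne\ell_2$ be null directions at $x_0$. As $(x,p_j)\to(x_0,\ell_j)$, the right side of \eqref{sphere} is at least a constant times $p_1^0p_2^0$. For bounded $p_3$ the left side is $O(p_1^0+p_2^0)$. Consequently:
\begin{equation}\label{kin}
\parbox{0.85\textwidth}{If $p_1,p_2$ are close enough to $\ell_1,\ell_2$, the sphere with diameter $p_1p_2$ encloses any given bounded set. Hence it meets any given window.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
\emph{Step 1. The map $\Psi$.} Take incoming windows $\U_1,\U_2$ at $x_0\in D_1$ with distinct null directions, and an outgoing window. After shrinking $\U_1,\U_2$, every pair $(x,p_1)\in\U_1$, $(x,p_2)\in\U_2$ has an open set of outcomes $p_3$ in the outgoing window, by \eqref{kin}. The resulting triple is regular, except for at most one $p_2$ for each $p_1$, at most one $p_1$ for each $p_2$, and finitely many $p_3$.

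For a regular triple, Corollary~\ref{cor:transfer} gives a point $x'\in D_2$ on both incoming rays with $\LL_{x'}=\LL_x$. By Lemma~\ref{lem:label}, $x'$ is determined by $(x,p_1)$ alone, and also by $(x,p_2)$ alone. So it depends only on $x$, and we call it $\Psi(x)$. Any two incoming windows can be compared with a third, so $\Psi$ is well defined on $D_1$. In every sufficiently small incoming window it has the following description:
\begin{equation}\label{char}
\parbox{0.85\textwidth}{$\Psi(x)$ is the unique point $x'$ of $J_2^+(x^-)\cap J_2^-(x^+)$ on the $g_2$-ray of $z(x,p)$ for which $\LL_{x'}=\LL_x$.}
\end{equation}
For $x\in V$ we may take the hypersurface next to $x$, and \eqref{char} gives $\Psi(x)=x$.

\emph{Step 2. Bijectivity.} Let $p\to\ell$ in \eqref{char}. The $g_2$-rays converge to a null geodesic from $V$ through $\Psi(x)$. After moving the hypersurface slightly to the past, they belong to an incoming window at $\Psi(x)$. By \eqref{char}, the map constructed from $M_2$ to $M_1$ sends $\Psi(x)$ to $x$. By symmetry, $\Psi$ is a bijection.

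\emph{Step 3. Smoothness.} Compactness and the uniqueness in \eqref{char} show that $\Psi$ is continuous. Locally, $\Psi(x)$ is a common point of two $g_2$-rays that depend smoothly on $x$ and are not tangent there. Two of the four equations for this intersection are nondegenerate in the two ray parameters. By the implicit function theorem, $\Psi$ is smooth.

\emph{Step 4. Isometry.} Let $s(x,p)$ and $s'(x,p)$ be the proper times from $z(x,p)$ to $x$ and to $\Psi(x)$, and let $p'$ be the velocity of the $g_2$-ray at $\Psi(x)$. Both times are smooth. In the first variation formulas for $s$ and $s'$, the terms at the common initial point agree. Hence $\kappa=s-s'$ depends only on $x$, and
$$
\Psi^*(p'^\flat)=p^\flat+d\kappa
$$
for $p$ in an open subset of $\PP_x$. The right sides span $T_x^*M_1$, so $d\Psi$ is invertible. Let $H$ be the dual metric of $\Psi^*g_2$. The polynomial $H(\eta+d\kappa,\eta+d\kappa)+1$ vanishes on an open piece of the irreducible quadric $g_1^{-1}(\eta,\eta)+1=0$. It is therefore a constant multiple of $g_1^{-1}(\eta,\eta)+1$. Comparing terms of degree two, one and zero gives $d\kappa=0$ and $H=g_1^{-1}$. Thus $\Psi$ is an isometry, and $d\Psi(p)=p'$ shows that it preserves the time orientation.

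\emph{Step 5. The kernel.} Take any collision at a point $x\in V$, and take $z_1,z_2,z_3$ on its rays very close to $x$. By strong causality, $x$ is the only collision point in each spacetime. Proposition~\ref{prop:two}, with a generic element of $\N_x$, shows that $W\alpha_1\alpha_2\alpha_3$ is the same in both. As the $z_j$ approach $x$, the ratios $\alpha_j^{(1)}/\alpha_j^{(2)}$ tend to $1$. Hence $W_1=W_2$ for $\mathsf t,\mathsf u<0$, and everywhere by continuity.
\end{proof}

\section{Determination of the distribution function}\label{sec4}
We now identify $D_1$ and $D_2$ by $\Psi$. Since $D$ is causally convex, all causal curves between its points stay in it. We put $\eta=\nu_1-\nu_2$, which vanishes over $V$. The aim is to prove that $\eta=0$ over $D$.

\subsection{Preliminaries}
The second linearization gives the following partial information.

\begin{lemma}\label{lem:c}
In a sufficiently small incoming window, the integral of $\eta$ along the ray from $z(x,p)$ to $(x,p)$ is a smooth function $c(x)$ of $x$ alone. In particular, $\eta(x,p)=dc(p)$ in the window.
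\end{lemma}
\begin{proof}
Call the integral $I_1(x,p)$. Define $I_2$ and $I_3$ in the same way for a second incoming window and an outgoing one, chosen as in Step 1 above. For a generic element of $\N_x$, the sum \eqref{sum} has one term, with the same $c_xW$ in both spacetimes. Hence
$$
I_1(x,p_1)+I_2(x,p_2)+I_3(x,p_3)=0
$$
for all collisions in these windows. For fixed $p_2,p_3$, the momentum $p_1$ can move on a surface with normal $\Pi_1r$. So $\nabla_pI_1(x,p_1)$ is parallel to $\Pi_1r$. As $p_3$ moves on the sphere with diameter $p_1p_2$, the direction of $\Pi_1r$ changes. Therefore $\nabla_pI_1=0$. The last claim follows from $XI_1=\eta$.
\end{proof}

To reach other momenta we use beams that are created inside $D$. By a \emph{Gaussian} we mean a nonzero multiple of $e^{\mathcal Q}$, where $\mathcal Q$ is a complex quadratic form with negative definite real part.

\begin{lemma}\label{lem:out}
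Let $\Omega=I^-(y)$. Let $\phi_1\in\B^{m_1}$ and $\phi_2\in\B^{m_2}$ be beams whose rays have exactly one common point $x_0$ in $\Omega$, and whose profiles converge to Gaussians near $x_0$. Let a third ray start at $x_0$ and form a collision with them. Suppose that $(J_1,J_2,J_3)\in\N_{x_0}$ and that these fields have no zeros. Then on $\Omega$,
$$
L^{-1}\big(0,Q(\phi_1,\phi_2)+Q(\phi_2,\phi_1)\big)\equiv(0,\phi_3),
$$
where $\phi_3\in\B^{m_1+m_2+6}$ is a beam on the third ray. After $x_0$ its profile converges to $\exp(-\int_{x_0}\nu\,ds)$ times a Gaussian. This Gaussian is bilinear in the two incoming Gaussians at $x_0$, and it does not otherwise depend on $f$.
\end{lemma}
\begin{proof}
Denote the momenta of the collision by $p_j^*$, and put $r^*=p_1^*+p_2^*-p_3^*$. The kernel $B$ is smooth off the diagonal and $p_1^*\ne p_2^*$. So the loss terms are negligible by Lemma~\ref{lem:beam}(1).

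Consider \eqref{gain}. The product $\phi_1\phi_2$ decreases rapidly in $(x-x_0,p_1-p_1^*,p_2-p_2^*)/\delta$. For fixed $(x,p_3)$ we integrate over a hypersurface in the variables $(p_1,p_2)$, with normal $(\Pi_1r,\Pi_2r)\ne0$. At the center of the beams, the gradient of the phase $\Phi_1+\Phi_2$ in these variables is $\mu(\Pi_1r^*,\Pi_2r^*)$, with $\mu\ne0$. The linear map $r\mapsto(\Pi_1r,\Pi_2r)$ is injective, and distinct points of $\PP_x$ are not proportional. So the tangential part of the gradient has size at least a constant times $|p_3-p_3^*|$, up to an error bounded by the distance from the center. Integration by parts therefore gives rapid decrease in $(p_3-p_3^*)/\delta$ as well.

By \eqref{compat}, $\Phi_1+\Phi_2-\Phi_3$ vanishes to second order at the collision. After factoring out $e^{i\Phi_3/\delta^2}$, derivatives at scale $\delta$ thus cost only powers of the rescaled variables. Rescaling the five variables of integration, we obtain
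$$
Q(\phi_1,\phi_2)+Q(\phi_2,\phi_1)\equiv\delta^{m_1+m_2+5}e^{i\Phi_3/\delta^2}a_\delta\Big(\frac{t-t(x_0)}\delta,\frac{\omega}\delta\Big),
$$
with $a_\delta$ bounded in the Schwartz class of $\R^7$. By dominated convergence, $a_\delta$ tends to a convergent Gaussian integral. The limit is a nonzero multiple of the exponential of a quadratic form, and it is a Schwartz function, so it is a Gaussian. Applying $\mathcal G$ integrates it in the first variable, gains a factor $\delta$, and inserts the attenuation. Lemma~\ref{lem:beam}(3) completes the proof.
\end{proof}

\subsection{A cascade of three collisions}
\begin{proposition}\label{prop:nu}
We have $\eta=0$ on $\PP|_D$.
\end{proposition}
\begin{proof}
Fix $x_0\in D$. We use four beams from the laboratory and three collisions,
$$
\hbox{(a) }(p_1,p_2)\to p_5,\qquad\hbox{(b) }(p_5,p_3)\to p_6,\qquad\hbox{(c) }(p_6,p_4)\to p_7,
$$
where $p_5\in\PP_{x_0}$ is arbitrary and ray $7$ returns to $V$. Let $r_a,r_b,r_c$ be the corresponding vectors $r$.

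\emph{Step 1. The region.} The null geodesics from $x_0$ to points of $V\cap\p J^\pm(x_0)$ are achronal. Moving their endpoints toward $x_0$, we find an outgoing null direction $\ell_+$ which reaches a point $y_0\in V$ strictly before its cut point. We also find an incoming null direction $\ell_-$ which reaches $V$ without conjugate points. The latter property is open, so we may take $\ell_-\ne\ell_+$.

Let $O\subset D$ be a small causally convex neighborhood of $x_0$, contained in a convex normal neighborhood. Choose an incoming window $\U$ at $\ell_-$ to which Lemma~\ref{lem:c} applies, and whose closure contains neither $\ell_+$ nor $p_5$. The function $c$ is unchanged when $\U$ shrinks. For small $\U$, its rays through $x_0$ have no conjugate points and no other common points between the hypersurface and their exit from $O$.

The set $J^+(x_0)\cap J^-(y_0)$ is the null segment from $x_0$ to $y_0$. So the future geodesics from $x_0$ with direction $p_5$, or with direction in $\overline\U$, leave $J^-(y_0)$ inside $O$. The geodesic of $\ell_+$ leaves $J^-(y_0)$ immediately after $y_0$, before any conjugate point. Since the causal relation is closed, these statements remain true for nearby geodesics and for $J^-(y)$, if $y\in V\cap I^+(y_0)$ is close to $y_0$. Put $\Omega=I^-(y)$, and choose a small outgoing window $\U_+$ at $\ell_+$ whose hypersurface lies in $\Omega$. From now on we follow rays only until they leave $\overline\Omega$.

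\emph{Step 2. The momenta at $x_0$.} Take $p_3$ and $p_4$ close to two distinct null directions in $\U$. Take $p_6\neq p_3$ close to $p_3$ on the sphere with diameter $p_5p_3$. By \eqref{kin} there is $p_7\in\U_+$ for which (c) is a collision.

If $p_1=p_2\in\U$, then $p_5$ lies outside the sphere with diameter $p_1p_2$. By \eqref{kin}, it lies inside for some other pair in $\U$. By connectedness there are $p_1,p_2\in\U$ for which (a) is a collision.

Let $n$ be a unit vector orthogonal to $p_3,p_5,p_6$, and put $v=\Pi_5r_a$ and $w=\Pi_6r_c$. On the set of collisions with one of the four momenta fixed, each of the other three is a submersion to $\PP_{x_0}$. Hence we can perturb $(p_4,p_7)$ and then $(p_1,p_2)$ so that the matrix
\begin{align}\label{matrix}
\begin{pmatrix}v\cdot n&w\cdot n\\ v\cdot p_3&w\cdot p_3\end{pmatrix}
\end{align}
is invertible with nonzero entries, and the following triples are linearly independent:
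\begin{align}\label{indep}
(p_i,p_4,p_6)\ \hbox{ for }i=1,2,3,5,\qquad(p_i,p_3,p_5)\ \hbox{ for }i=1,2.
\end{align}

\emph{Step 3. The rays.} Let $\gamma_5$ and $\gamma_6$ be the geodesics through $x_0$ with velocities $p_5$ and $p_6$. Place (b) at $x_0$, (a) at $x_a=\gamma_5(-s)$, and (c) at $x_c=\gamma_6(s')$, moving the momenta by parallel transport. First fix $s'>0$ small, and then let $s>0$ be arbitrarily small. Rays $1,2,3,4$ come from $V$. Rays $5,6,7$ start at $x_a,x_0,x_c$.

By Step 1, the pairs of rays $(1,2)$, $(5,3)$ and $(6,4)$ meet only at $x_a$, $x_0$ and $x_c$, respectively. We claim that the pairs
\begin{align}\label{disjoint}
(1,3),\ (2,3),\ (1,4),\ (2,4),\ (3,4),\ (5,4)
\end{align}
do not meet. Let $s=0$ and $s'\to0$. A common point of ray $4$ and one of the rays $1,2,3,5$ would lie within $O(s')$ of $x_0$. Rescaling normal coordinates by $s'$ would then give intersecting lines $\R p_i$ and $p_6+\R p_4$, contrary to \eqref{indep}. This disjointness persists for small $s$. The pairs $(1,3)$ and $(2,3)$ are treated in the same way, rescaling by $s$.

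\emph{Step 4. The Jacobi fields.} We need fields $J_1,\dots,J_7$ without zeros that satisfy \eqref{compat} at the three collisions, with multipliers $\mu_a,\mu_b,\mu_c$. The multipliers prescribe the values of $J_5$ at $x_a,x_0$ and of $J_6$ at $x_0,x_c$, so they determine $J_5$ and $J_6$. The field $J_3$ is then determined by
$$
J_3(x_0)=\mu_b\Pi_3r_b,\qquad\dot J_3(x_0)=\dot J_6(x_0)-\dot J_5(x_0),
$$
provided that the last vector is orthogonal to $p_3$. For $\mu_b=0$ we have
$$
\dot J_5(x_0)=-\frac{\mu_a}s\,(v+o(1)),\qquad\dot J_6(x_0)=\frac{\mu_c}{s'}\,(w+o(1)),
$$
where the errors are small with $s$ and $s'$. By \eqref{matrix}, the equations $\dot J_3(x_0)\cdot n=1$ and $\dot J_3(x_0)\cdot p_3=0$ determine $\mu_a$ and $\mu_c$, and both are nonzero. Then $J_3,J_5,J_6$ vanish only at $x_0$, and their derivatives there have nonzero $n$-components.

Now solve the same two equations with a small $\mu_b\neq0$. Outside a fixed neighborhood of $x_0$, the three fields still have no zeros. Inside it, their components along the parallel extension of $n$ vanish only at $x_0$, because $\Pi_jr_b\perp n$. At $x_0$ they equal $\mu_b\Pi_jr_b\ne0$. So $J_3,J_5,J_6$ have no zeros.

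Given $J_5$, the pairs $(J_1,J_2)$ satisfying \eqref{compat} at $x_a$ form an affine plane. We may add to them any fields vanishing at $x_a$ with $\dot J_1(x_a)=-\dot J_2(x_a)\perp p_1,p_2$. These fields form an isotropic plane on each ray. They have no other zeros, and $J_1(x_a),J_2(x_a)\neq0$. By Lemma~\ref{lem:generic}, we can choose $J_1$ and $J_2$ without zeros. The same argument at $x_c$ gives $J_4$ and $J_7$.

\emph{Step 5. The fourth linearization.} Launch beams along rays $1,2,3,4$. We solve \eqref{hier} on $\Omega$ by induction on $|A|$, using Lemma~\ref{lem:out} and \eqref{disjoint}. In both spacetimes, every $h_A$ is negligible. The functions $\phi_{12}$, $\phi_{123}$ and $\phi_{1234}$ are beams on rays $5$, $6$ and $7$, in $\B^6$, $\B^{12}$ and $\B^{18}$. All other $\phi_A$ with $|A|\ge2$ are negligible.

Put a detector with Jacobi field $J_7$ on ray $7$, over $V\cap\Omega$. Then $\delta^{-24}\int\Theta\,\phi_{1234}$ has a nonzero limit, which depends on $f$ only through the attenuations along the seven legs. By \eqref{detect}, the integrals of $\eta$ over the seven legs add up to zero. Legs $3,4,6,7$ do not depend on $s$, and by Lemma~\ref{lem:c} legs $1$ and $2$ each contribute $c(x_a)$. Therefore
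$$
2c(\gamma_5(-s))+\int_{-s}^0\eta(\gamma_5,\dot\gamma_5)\,d\tau
$$
is constant for small $s>0$. Differentiating at $s=0$ gives $\eta(x_0,p_5)=2\,dc(p_5)$ for every $p_5\in\PP_{x_0}$. On the other hand, $\eta(x_0,p)=dc(p)$ for $p$ in an open set, by Lemma~\ref{lem:c}. Hence $dc=0$ at $x_0$, and $\eta(x_0,\cdot)=0$.
\end{proof}

\subsection{Recovery of $f$}
It remains to invert, in each fiber, the convolution with the radial function $B$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The first claim is Proposition~\ref{prop:nu}. Fix $x\in D$ and put $F=(f_1-f_2)(x,\cdot)$, so that $F*B=0$ on $\PP_x$. By \eqref{B} and \eqref{symbol}, there are finitely many real exponents $\lambda_k$ with
$$
B(\rho)\sinh\rho=\sum_kb_ke^{\lambda_k\rho}+O(e^{-3\rho})\quad\hbox{as }\rho\to\infty,
$$
and the same bound holds for the derivatives of the remainder. On radial functions, $(\Delta+1)u=\p_\rho^2(u\sinh\rho)/\sinh\rho$ for $\rho>0$. Therefore
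$$
B_0=\prod_k(\Delta+1-\lambda_k^2)\,B
$$
is the sum of a compactly supported distribution and a function which is $O(e^{-4\rho})$.

By \eqref{W} and \eqref{B}, $B$ behaves like a positive multiple of $\rho$ near the origin, so it is not smooth. By elliptic regularity, $B_0\ne0$. Its spherical transform is thus a real analytic function on $\R$ that does not vanish identically. The Fourier transform on hyperbolic space is injective, and it turns convolution with $B_0$ into multiplication by this function \cite[Chapter III]{Helgason}. Since $F$ decays exponentially in $p^0$ and $F*B_0=0$, we conclude that $F=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Condition \eqref{symbol} holds for $W=c\,\mathsf s$, so Theorems~\ref{thm1} and \ref{thm2} apply. By \eqref{B}, $B=4\pi c\sinh\rho$. The formula follows from the identities $(\Delta-3)\sinh\rho=2/\sinh\rho$ and $(\Delta+1)(1/\sinh\rho)=-4\pi\delta_0$.
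\end{proof}

\end{document}
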